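# An Aldous–Hoover theorem for $GL(\infty,q)$ and an inverse theorem for directional Gowers norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an explicit representation of every random array on an infinite-dimensional vector space over $\mathbb F_q$ whose law is invariant under $GL(\infty,q)$. The independent uniform variables of the Aldous–Hoover theorem are supplemented by Haar-random elements of free pro-$p$ groups. The main step is a qualitative inverse theorem for the Gowers norm along an arbitrary list of subspaces of $\mathbb F_p^n$.

## 1. Introduction

Let $q$ be a power of a prime $p$, let $V=\bigcup_n\mathbb F_q^n$, and let $GL(\infty,q)=\bigcup_n GL(n,\mathbb F_q)$. Gnedin and Olshanski [GO] treat invariance under this group as a $q$-analogue of exchangeability, and they classify the invariant random subspaces of $V$. For the symmetric group, the Aldous–Hoover theorem [Al, Ho] describes all invariant random arrays. We prove the corresponding theorem for $GL(\infty,q)$.

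### 1.1. The representation theorem

For a finite-dimensional $\mathbb F_q$-space $W$, let $F_b(W)$ be the free pro-$p$ group on the nonzero linear maps $W\to\mathbb F_q^b$. Identify the zero map with the identity element. Put
$$\mathsf N(W)=\prod_{b\ge1}F_b(W)^{\mathbb N}.$$
A linear map $W'\to W$ induces a homomorphism $\mathsf N(W)\to\mathsf N(W')$ by composition.

A *noise* is a Haar-random element $\eta$ of $\varprojlim_{W\subset V}\mathsf N(W)$. Concretely, each component of $\eta$ is the limit in law of a long word $\ell_1\ell_2\cdots\ell_n$ in independent uniform linear maps $V\to\mathbb F_q^b$.

An *$s$-frame* is an injective linear map $\mathbb F_q^s\to V$. For a $k$-frame $v$, write $\eta\circ v\in\mathsf N(\mathbb F_q^k)$ for the pullback of $\eta$. To each frame $u$ attach a noise $\eta_u$ and a uniform variable $\xi_u\in[0,1]$, all independent. For the unique $0$-frame, set $\xi_u=0$ instead.

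**Theorem 1.** *Let $(X_v)$ be a random array indexed by the $k$-frames, with values in a standard Borel space. Its law is invariant and ergodic under $GL(\infty,q)$ if and only if there is a Borel function $F$ such that*
$$(X_v)_v\ \overset{\rm law}{=}\ \Big(F\big((\xi_{vA},\ \eta_{vA}\circ v)_A\big)\Big)_v,$$
*where $A$ ranges over the injective linear maps $\mathbb F_q^s\to\mathbb F_q^k$, $0\le s\le k$.*

General invariant laws are mixtures of these. The theorem covers, for instance, all invariant random graphs on projective space and all invariant colourings of the Grassmannian of $k$-planes. The ergodic random subspaces of [GO] are kernels of independent uniform linear forms, and so use only the abelianization of one noise.

### 1.2. The inverse theorem

Let $\mathbf H=(H_1,\dots,H_m)$ be subspaces of a finite $\mathbb F_p$-space $G$. Define
$$\langle u_\omega\rangle_{\mathbf H}=\mathbb E_{x\in G,\,h_j\in H_j}\prod_{\omega\in\{0,1\}^m}u_\omega(x+\omega\cdot h),\qquad \|f\|_{\mathbf H}^{2^m}=\langle \mathcal C^{|\omega|}f\rangle_{\mathbf H},$$
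where $\mathcal C$ is complex conjugation. A function is a *$K$-polynomial of degree $\le d$* if all its $(d+1)$-fold differences along the subspace $K$ vanish. Its restrictions to different cosets of $K$ are unrelated. Write $e(t)=e^{2\pi it}$.

**Theorem 2.** *For all $p$, $m$ and $\varepsilon>0$ there are $d$ and $c>0$ with the following property. If $|f|\le1$ and $\|f\|_{\mathbf H}\ge\varepsilon$, then there are $H_j$-polynomials $\varphi_j:G\to\mathbb F_p$ of degree $\le d$ such that*
$$\Big|\mathbb E_x\, f(x)\,e\big((\varphi_1(x)+\dots+\varphi_m(x))/p\big)\Big|\ge c .$$

Conversely, such a correlation makes the norm with each $H_j$ repeated $d+1$ times at least $c$. The constants do not depend on $G$ or on the relative position of the subspaces.

### 1.3. Earlier work

Candela, González-Sánchez and Szegedy [CGS] represented the affine-invariant random colourings of the points of $\bigcup_n\mathbb F_2^n$, answering a question of Austin. Atar and Levit [AL] study invariant random subgroups of the finitary special linear group. The extension of the Aldous–Hoover theorem in [CT] assumes trivial definable closure, which excludes vector spaces. I know of no earlier representation of general invariant arrays for $k\ge2$.

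When all $H_j$ coincide, Theorem 2 is due to Bergelson, Tao and Ziegler [BTZ, TZ1]. Milićević [Mi] treated, in high characteristic, lists consisting of independent subspaces and copies of their sum; see also Leng [Le]. Austin studied the case of norm equal or close to $1$ [Au2], and certain ergodic analogues [Au1]. The lack of a general structure theorem is noted in [TZ2]. Theorem 2 appears to be new already for three distinct directions in $\mathbb F_p^n\times\mathbb F_p^n$, the norm that controls axis-parallel squares.

Milićević [Mi] conjectured Theorem 2 with specific degrees independent of $\varepsilon$. **We prove only the form in which $d$ may depend on $\varepsilon$, and we obtain no effective bounds.** This form suffices for Theorem 1.

The use of group cohomology for this problem goes back to [Au2]. Lemma 3.1 adapts an idea of Austin and Moore [AM], and §4.1 adapts arguments of Host and Kra [HK] and Szegedy [Sz].

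## 2. Preliminaries

In §§2–4, a *space* is an ultraproduct of finite $\mathbb F_p$-spaces with its Loeb probability measure. Subspaces, linear maps and polynomials are internal, and degrees are standard integers. We write $u\in\mathcal A$ when $u$ is $\mathcal A$-measurable. Let $\mathbb T=\mathbb R/\mathbb Z$, let $|t|$ be the distance from $t$ to $0$, and let $\mathcal U(\mathcal A)$ be the group of $\mathcal A$-measurable $\mathbb T$-valued functions, modulo null sets.

We use Fubini's theorem for Loeb measures freely. It shows that a translation-invariant function is constant. It also shows that $\int u(\cdot,t)\,dt\in\mathcal A$ whenever almost every slice $u(\cdot,t)$ lies in $\mathcal A$: test against functions orthogonal to $L^2(\mathcal A)$.

**Polynomial factors.** A function is *$K$-finite* if it is a function of finitely many $\mathbb F_p$-valued $K$-polynomials. These functions generate a $\sigma$-algebra $P_K$. A $\mathbb Z/p^N$-valued function is $K$-finite exactly when it is a $K$-polynomial, because maps between finite abelian $p$-groups are polynomial and polynomial maps compose. A nonzero polynomial of degree $\le d$ has support of measure at least $2^{-d}$.

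A linear surjection taking $L$ into $K$ pulls $P_K$ back into $P_L$. Approximation by finitely many generators gives the following *slicing* property: if $u\in\bigvee_i P_{L_i}$ on $\Omega\times T$ and $L_i\supset K_i\times0$, then $u(\cdot,t)\in\bigvee_iP_{K_i}$ for almost every $t$.

**Box factors.** The *dual functions* $x\mapsto\int\prod_{\omega\ne0}u_\omega(x+\omega\cdot h)\,dh$, with $u_\omega$ bounded, span a dense subspace of $L^2(Z_{\mathbf H})$ for a $\sigma$-algebra $Z_{\mathbf H}$. We use these standard facts (see [TZ2]):

- $\|u\|_{\mathbf H}=0$ if and only if $\mathbb E(u|Z_{\mathbf H})=0$.
- $\langle u_\omega\rangle_{\mathbf H}$ depends only on the functions $\mathbb E(u_\omega|Z_{\mathbf H})$.
- $Z_{\mathbf H}$ grows when the list is lengthened or a subspace is shrunk.

Let $Z^\infty_{\mathbf H}$ be the join of the factors obtained by repeating the entries of $\mathbf H$ arbitrarily often. We need one more property.

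**(C)** *The projection $\mathbb E(\cdot|Z_{\mathbf H})$ commutes with $\mathbb E(\cdot|\mathcal A)$ for every translation-invariant $\sigma$-algebra $\mathcal A$. It also commutes with pullback by a linear surjection that carries one list onto another.*

Indeed, dual functions of $\mathcal A$-measurable functions lie in $\mathcal A$. So a bounded $u\in\mathcal A$ orthogonal to $L^2(\mathcal A\cap Z_{\mathbf H})$ has norm zero. Pullback preserves both norms and dual functions.

We quote three theorems, in their ultraproduct forms.

**(I) Inverse theorem** [TZ1]. A bounded function on $K$ with positive $U^d$ norm correlates with $e(\varphi)$ for a $\mathbb T$-valued polynomial $\varphi$ of degree $<d$. Such a $\varphi$ is a constant plus a $p^{-N}\mathbb Z/\mathbb Z$-valued polynomial, with $N=N(d)$. Applied on the cosets of $K$, this gives $Z_K^\infty=P_K$.

**(II) Concatenation** [TZ2]. $Z_{\mathbf H}\cap Z_{\mathbf L}\subset Z_{(H_i+L_j)_{i,j}}$. One can deduce this from the version in [TZ2] for actions of countable $\mathbb F_p$-spaces. By the mean ergodic theorem, any given function lies in a separable factor for a countable subgroup on which the relevant norms equal the Host–Kra seminorms.

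**(III) Bias implies low rank** [KL]. If $P$ is an $\mathbb F_p$-valued polynomial of degree $\le d$, $d\geq1$, and $|\int e(P/p)|\ge\varepsilon$, then $P$ is a function of $O_{p,d,\varepsilon}(1)$ polynomials of degree $<d$.

By the usual compactness argument, Theorem 2 is equivalent to the following statement. The equivalence holds separately for each pattern of repetitions in the list.

**Theorem 3.** *In every space, $Z_{\mathbf H}\subset\bigvee_jP_{H_j}$. Hence $Z^\infty_{\mathbf H}=\bigvee_jP_{H_j}$.*

The next lemma is how we use the induction hypothesis. Let $\Lambda$ be a finite join-semilattice, and let $L_\phi$, $\phi\in\Lambda$, be subspaces with $L_{\phi\vee\psi}=L_\phi+L_\psi$. Put $P_\phi=P_{L_\phi}$. For an upward closed set $I\subset\Lambda$, put $\mathcal U_I=\mathcal U(\bigvee_{\phi\in I}P_\phi)$.

**Lemma 2.1.** *Suppose every element of $\Lambda$ has at most $s$ upper covers, and Theorem 3 holds for lists with at most $s$ distinct entries. Then:*

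*(a) $P_\phi$ is conditionally independent of $\bigvee_{\psi\not\le\phi}P_\psi$ given $\bigvee_{\psi>\phi}P_\psi$.*

*(b) For upward closed sets $I,J_1,\dots,J_n$, we have $\mathcal U_I\cap\sum_l\mathcal U_{J_l}=\sum_l\mathcal U_{I\cap J_l}$.*

*Proof.* (a) Let $\mathcal Z=Z^\infty_{(L_\psi)_{\psi\not\le\phi}}$. It contains every $P_\psi$ with $\psi\not\le\phi$. For bounded $u\in P_\phi$, properties (C), (I) and (II) give
$$\mathbb E(u|\mathcal Z)\in Z^\infty_{(L_{\phi\vee\psi})_{\psi\not\le\phi}}.$$
Each $L_{\phi\vee\psi}$ here contains the subspace of an upper cover of $\phi$. By hypothesis, the last algebra is therefore contained in $\bigvee_{\psi>\phi}P_\psi$.

(b) Let $g=\sum g_l$ with $g\in\mathcal U_I$ and $g_l\in\mathcal U_{J_l}$. Choose countably generated subalgebras $\sigma(Y_\phi)\subset P_\phi$ which retain these measurability properties and satisfy (a). This is possible by adjoining the necessary conditional expectations countably many times. The joint law of the $Y_\phi$ can then be realized as
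$$Y_\phi=\Psi_\phi\big((Y_\psi)_{\psi>\phi},\,\zeta_\phi\big)$$
with independent uniform variables $\zeta_\phi$. Fix generic values of $\zeta_\phi$ for all $\phi\notin I$. The identity $g=\sum g_l$ survives and $g$ is unchanged. Each $g_l$ becomes a function of $(Y_\psi)_{\psi\in I\cap J_l}$. ∎

## 3. A vanishing theorem

Let $K\le G$, and embed $K$ diagonally in $G^{j+1}$. In this section a *coset* is a coset of this diagonal. Let $C^j(K)=\mathcal U(P_K)$ on $G^{j+1}$, with the coboundary
$$\delta z(x_0,\dots,x_{j+1})=\sum_v(-1)^vz(x_0,\dots,\widehat{x_v},\dots,x_{j+1}).$$
The $0$-cocycles are the constants.

**Proposition 3.** *The complex $C^\bullet(K)$ is exact in every positive degree.*

Let $\mathrm{Pol}^j$ be the group of $K$-polynomials on $G^{j+1}$ with values in some $p^{-N}\mathbb Z/\mathbb Z$. These functions are defined everywhere, and they are dense in $C^j(K)$. We show that $\mathrm{Pol}^\bullet$ is exact, and that small cocycles have small primitives *uniformly in the polynomial degree*. Implied constants depend only on $j$.

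### 3.1. Four lemmas

Take any internal translation-invariant group norm on the functions $K\to p^{-N}\mathbb Z/\mathbb Z$. For a tuple $\sigma$, write $\|z\|(\sigma)$ for the norm of $k\mapsto z(\sigma+k)$.

**Lemma 3.1.** *Let $j\ge1$, and let $z\in\mathrm{Pol}^j$ be a cocycle with $\mathbb E\|z\|\le\varepsilon$. Then there is $a\in\mathrm{Pol}^{j-1}$ with $\mathbb E\|a\|=O(\varepsilon)$ and $\|z-\delta a\|=O(\varepsilon)$ everywhere.*

*Proof.* All averages and choices here are internal. Let $\nu(\sigma)$ be the average of $\|z\|$ over the tuples beginning with $\sigma$. Suppose $\nu\le\varepsilon$ on $G^s$, where $s<j$; this holds for $s=0$. By Markov's inequality, for each $\sigma\in G^{s+1}$ there is $y_\sigma$ with
$$\nu(\sigma,y_\sigma)\le3\nu(\sigma),\qquad \sum_{v}\nu(\sigma\setminus v,y_\sigma)\le3(s+1)\varepsilon.$$
Choose these points so that $y_{\sigma+k}=y_\sigma+k$ for $k\in K$. Then $a(\sigma,\mathbf y)=(-1)^{s+1}z(\sigma,y_\sigma,\mathbf y)$ lies in $\mathrm{Pol}^{j-1}$, and $\mathbb E\|a\|\le3\varepsilon$. The cocycle identity at $(\sigma,y_\sigma,\mathbf y)$ gives
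$$(z-\delta a)(\sigma,\mathbf y)=\sum_{v=0}^s\big(\pm z(\sigma\setminus v,y_\sigma,\mathbf y)\pm a(\sigma\setminus v,\mathbf y)\big).$$
The average norm of the right side over $\mathbf y$ is at most $6(s+1)\varepsilon$. This advances $s$ by one. When $s=j$, average the identity $z(\sigma)=\sum_v\pm z(\sigma\setminus v,y)$ over $y$. ∎

For a linear projection $\pi:G\to K$ and a cocycle $z$, the prism formula reads
$$z-z\circ\pi=\delta\Big(\sum_i(-1)^iz(\pi x_0,\dots,\pi x_i,x_i,\dots,x_{j-1})\Big).\tag{1}$$
Every term is $K$-polynomial if $z$ is.

**Lemma 3.2.** *$\mathrm{Pol}^\bullet$ is exact in positive degrees.*

*Proof.* By (1) we may take $G=K$. Let $M_d$ be the module of polynomials $\mathbb F_p^n\to\mathbb Z/p^N$ of degree $\le d$. It suffices to show that $H^j(\mathbb F_p^n,M_d)\to H^j(\mathbb F_p^n,M_{d'})$ is zero for $j\ge1$, with $d'$ independent of $n$.

Compute cohomology with the tensor product of the periodic resolutions of the $n$ cyclic factors. For the module of all functions, the cochain complex is $A^{\otimes n}$, where $A$ is the complex for $n=1$. The complex $A$ resolves the constants by free $\mathbb Z/p^N$-modules. These modules are injective, so there is a homotopy $h$ from the identity of $A$ to the map $\epsilon$ that evaluates at $0$ in degree zero.

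The operator $\sum_s\epsilon^{\otimes(s-1)}\otimes h\otimes1^{\otimes(n-s)}$ contracts $A^{\otimes n}$ in positive degrees. Each summand only substitutes constants for variables and multiplies by functions of one variable. It therefore raises polynomial degree by $O_{p,N}(1)$. ∎

**Lemma 3.3.** *Let $u:K\to\mathbb C$ be $K$-finite, and let $E$ be spanned by $n$ independent uniform vectors of $K$. Then $\sup_x|\mathbb E_{y\in E}u(x+y)-\int u|\to0$ in probability as $n\to\infty$.*

*Proof.* Induct on the maximal degree of the polynomials defining $u$. If a nontrivial linear combination of them is biased, (III) lets us replace a polynomial of largest degree in that combination by finitely many of smaller degree. This process terminates. By Fourier expansion, we may therefore assume that $u=e(P/p)$ and $\int u=0$.

Let $E'$ be spanned by the first $n'$ vectors. By Cauchy–Schwarz,
$$|\mathbb E_{y\in E}u(x+y)|^2\le\mathbb E_{y'\in E'}\mathbb E_{y\in E}\,u(x+y+y')\overline{u(x+y)}.$$
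By induction, the right side converges uniformly in $x$, in probability, to $\mathbb E_{y'\in E'}\int u(x+y')\overline{u(x)}\,dx$. This quantity is nonnegative, and its expectation tends to $|\int u|^2=0$ as $n'\to\infty$. ∎

Call a bounded real function *rational* if, outside a set of $K$-cosets of arbitrarily small measure, it agrees almost everywhere with a $K$-finite $\mathbb Z[1/p]$-valued function.

**Lemma 3.4.** *On $K\times\Theta\times\Theta'$, let $\mathcal D$ be generated by the functions of $(x,\theta)$ and the functions of $(\theta,\theta')$. Then $\mathbb E(\cdot|\mathcal D)$ preserves rationality.*

*Proof.* We may assume $u=F(Q,P_1,\dots,P_s)$, where $F$ is $\mathbb Z[1/p]$-valued, $Q$ is a list of $\mathcal D$-measurable $K$-polynomials, and the $P_i$ are $K$-polynomials of positive degree. By exhaustion, it suffices to prove the claim over a positive-measure subset of any positive-measure set $S\subset\Theta\times\Theta'$.

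Suppose $\mathbb E(e(P/p)|\mathcal D)$ vanishes over $S$ for every nontrivial combination $P$ of the $P_i$. Then $\mathbb E(u|\mathcal D)=p^{-s}\sum_yF(Q,y)$ over $S$, as required.

Otherwise, Cauchy–Schwarz gives a combination $P$ and a point $\theta'_0$ such that $P(\cdot,\theta,\theta')-P(\cdot,\theta,\theta_0')$ has bias bounded below on a positive-measure subset of $S$. Add $P(x,\theta,\theta'_0)$ to $Q$. By (III), after shrinking the subset we may replace a $P_i$ of largest degree in $P$ by polynomials of smaller degree. Those of degree zero join $Q$. This process terminates. ∎

### 3.2. Small cocycles have small primitives

**Lemma 3.5.** *Let $j\ge1$, and let $\varepsilon>0$ be small in terms of $j$. Every cocycle $z\in\mathrm{Pol}^j$ with $\int|z|<\varepsilon$ equals $\delta a$ for some $a\in\mathrm{Pol}^{j-1}$ with $\int|a|=O(\varepsilon)$.*

*Proof.* We modify $z$ repeatedly by coboundaries of such small cochains. By Lemma 3.1 for the mean norm, we may assume that $|z|$ has mean $O(\varepsilon)$ on every coset. Formula (1) then reduces us to $G=K$, with the same bound on every coset.

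**Step 1: making $z$ uniformly small.** Let $E\le K$ be finite. Let $D^{s,t}$ consist of the functions $u(\sigma;\mathbf y)$ on $K^{s+1}\times E^{t+1}$ which lie in $\mathrm{Pol}^s$ for each $\mathbf y$ and satisfy
$$u(\sigma+y';\mathbf y-y')=u(\sigma;\mathbf y)\qquad(y'\in E).$$
The coboundaries $\delta'$ in $\sigma$ and $\delta''$ in $\mathbf y$ make this a double complex, with $D^{s,0}\cong\mathrm{Pol}^s$. Both are bounded for the seminorm
$$N(u)=\int\sup_{k\in K}\mathbb E_{\mathbf y}|u(\sigma+k;\mathbf y)|\,d\sigma.$$

For $s+t=j$, define the shuffle sum
$$z^t(\sigma;\mathbf y)=\sum\pm z(x_{s_0}+y_{t_0},\dots,x_{s_j}+y_{t_j}),$$
taken over the monotone lattice paths from $(0,0)$ to $(s,t)$. The Eilenberg–Zilber shuffle product is a chain map. Hence $(z^t)_t$ is a cocycle of the total complex, and $z^0=z$.

We can choose $E$ so that $N(z^t)=O(\varepsilon)$ for all $t$. To see this, span $E$ by $n$ random vectors and condition on the differences $y_i-y_0$. Then $E$ still contains $n-t$ independent uniform vectors. For each path we are averaging over $y_0\in E$ the restriction of $|z|$ to a coset, which is $K$-finite with mean $O(\varepsilon)$. Lemma 3.3 and dominated convergence give the bound for large $n$.

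Next suppose $u\in D^{s,t}$, $t\ge1$, and $\delta''u=0$. Then $u=\delta''w$, where $w(\sigma;\mathbf y)=u(\sigma;y_\sigma,\mathbf y)$. Choose $y_\sigma\in E$ to minimize $\mathbb E_{\mathbf y}|u(\sigma;y_\sigma,\mathbf y)|$. Break ties by minimizing $\ell(x_0+y_\sigma)$, for a fixed linear projection $\ell:K\to E$ and a fixed order on $E$. Since $E$ is finite, $y_\sigma$ is $K$-finite. Also $y_{\sigma+y'}=y_\sigma-y'$ for $y'\in E$. Thus $w\in D^{s,t-1}$ and $N(w)\le N(u)$.

Use these primitives to remove $z^j,z^{j-1},\dots,z^1$ in turn by total coboundaries. What remains is an $E$-invariant cocycle $z'=z-\delta a$ with $N(a),N(z')=O(\varepsilon)$. By invariance, $N(z')=\int\sup_k|z'(\sigma+k)|\,d\sigma$. Lemma 3.1 for the supremum norm now lets us assume that $|z|=O(\varepsilon)$ everywhere.

**Step 2: making $z$ constant on cosets.** Since $z$ is uniformly small, it lifts to a real $K$-finite $\mathbb Z[1/p]$-valued cocycle of size $O(\varepsilon)$. We also call the lift $z$.

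On a power of $K$, let $K_v$ translate only the variable $x_v$, and put $\Pi_v=\mathbb E(\cdot|Z_{K_v,K})$. With at least two variables we have $K_v\cap K=0$. Then $Z_{K_v,K}$ is the join of the two invariant algebras, namely those of the functions not involving $x_v$ and of the functions of the differences. By Lemma 3.4, $\Pi_v$ preserves rationality. By (C), the $\Pi_v$ commute with each other and with the face maps. For $\tau\subset\{0,\dots,j\}$ put
$$z_\tau=\prod_{v\in\tau}(1-\Pi_v)\prod_{v\notin\tau}\Pi_v\,z.$$

Apply the same operator, together with $\Pi_y$, to the identity $z(\sigma)=\sum_v(-1)^vz(y,\sigma\setminus v)$. The terms with $v\in\tau$ vanish. For $\tau\ne\emptyset$ substitute $y=x_{\min\tau}+\gamma$, with one fixed generic $\gamma$. Summing over $\tau\neq\emptyset$ gives $z-z_\emptyset=\delta a$ almost everywhere, where
$$a(x_0,\dots,x_{j-1})=\sum_{\emptyset\ne\tau\subset\{0,\dots,j-1\}}z_{\tau+1}(x_{\min\tau}+\gamma,x_0,\dots,x_{j-1}).$$
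This $a$ is rational and uniformly $O(\varepsilon)$.

It remains to treat the cocycle $z_\emptyset$. Each $\Pi_v$ is linear over the functions of the differences. So $\Pi_1\cdots\Pi_jz$ lies in the join of their algebra with $\sigma(x_0)$. On functions of $x_0$, the operator $\Pi_0$ projects onto $Z_{K,K}$, which is generated by the characters. Hence, on almost every coset, $z_\emptyset$ is both $K$-finite and a limit of trigonometric polynomials.

Distinct translates of a $K$-finite function on $K$ are uniformly separated in $L^2$. So on almost every coset $z_\emptyset$ is invariant under a subspace of finite index. Its average over a large random finite subspace is therefore constant on all cosets outside a set of measure $\varepsilon$. The prism formula for generic translations shows that this average differs from $z_\emptyset$ by the coboundary of a rational cochain of size $O(\varepsilon)$.

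Replace the rational primitives by $K$-finite ones of the same size, changing them on a set of cosets of measure at most $\varepsilon$. Reduce modulo $1$. We may now assume that $|z|=O(\varepsilon)$ everywhere, and that $z$ is constant on all cosets outside a set of measure $O(\varepsilon)$. Apply Lemma 3.1 to the norm $\sup|u|+1_{\{u\text{ nonconstant}\}}$. This makes $z$ constant on every coset, and it remains uniformly $O(\varepsilon)$.

**Step 3: invariant cocycles.** The small real lift of $z$ equals $\delta b$, where $b=\mathbb E_yz(y,\cdot)$ is internal, $K$-invariant and $O(\varepsilon)$. If $j=1$, then $b$ is constant and $z=0$.

If $j\ge2$, recall that $H^{j-1}(\mathbb F_p^n,\mathbb T)$ is killed by $p$, by the Künneth formula. So for every large $N'$ we have $p^{N'}b\equiv\delta\psi\pmod 1$ for some $K$-invariant $\psi$ with values in $[0,1)$. Then $b-p^{-N'}\delta\psi$ is a small primitive in $\mathrm{Pol}^{j-1}$. ∎

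*Proof of Proposition 3.* Let $c\in C^j(K)$ be a cocycle. Choose $c_n\in\mathrm{Pol}^j$ with $\int|c-c_n|<2^{-n}$. Lemma 3.5, applied to $\delta c_n$, corrects $c_n$ by $O(2^{-n})$ to an exact cocycle $c_n'$ for all $n\ge n_0$. By Lemma 3.2, $c'_{n_0}$ has a primitive. By Lemma 3.5, $c'_{n+1}-c'_n$ has a primitive of size $O(2^{-n})$. The sum of all these primitives converges to a primitive of $c$. ∎

## 4. Proof of Theorems 2 and 3

Write the list as $\mathbf H=(H_{i(1)},\dots,H_{i(m)})$, where $i:[m]\to[r]$ is onto. We induct on $r$, and then on $m$. The case $r=1$ is (I), so let $r\ge2$.

In Theorem 2 we may work separately on each coset of $\sum H_i$. We may therefore assume $G=\sum H_i$. Put $Z=Z_{\mathbf H}$ and $B=\bigvee_iP_{H_i}$. Write $B(G\times T)$ for the corresponding algebra when the $H_i$ act on the first factor. Suppose, for a contradiction, that $Z\not\subset B$.

### 4.1. An eigenfunction over $B$

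For $f:G\to\mathbb T$, put $\Delta f(x,h)=\sum_\omega(-1)^{|\omega|}f(x+\omega\cdot h)$. Let $\mathcal W$ be the $\sigma$-algebra on the space of cubes $(x,h)$ generated by the functions $b(x+\omega\cdot h)$ with $b\in B$.

**Lemma 4.1.** *There is a measurable $f:G\to\mathbb T$ such that $f\notin B$, $f(x+\gamma)-f(x)\in B(G\times G)$, and $\Delta f\in\mathcal W$.*

*Proof.* **Translates of functions in $Z$.** Let $u$ be a dual function, and let $H$ be an entry of the list. A change of variables gives
$$u(x+h)=\int_H v(x+h')D_{h'}(x,h)\,dh'.$$
Here $v$ is bounded, and $D_{h'}$ is a dual function on $G\times H$ for the list with that entry omitted. By induction $D_{h'}\in B(G\times H)$.

Both $u(x+h)$ and $D_{h'}$ lie in the factor $Z_{\mathbf H}$ of $G\times H$. Projecting onto this factor replaces $v$ by $\mathbb E(v|Z)$. Hence $u(x+h)\in Z(x)\vee B(G\times H)$ for every $u\in Z$, where $Z(x)$ means $Z$ in the variable $x$. Iterate this for $H_1,\dots,H_r$, and slice along a complement to the kernel of $\prod H_i\to G$. We obtain
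$$u(x+\gamma)\in Z(x)\vee B(G\times G).\tag{2}$$

**A finite-dimensional cocycle.** By (C), there is a bounded nonzero $u\in Z$ with $\mathbb E(u|B)=0$. Use the coordinates $x$ and $x'=x+\gamma$ on $G\times G$. By (2), for some bounded $v$ the kernel
$$\kappa(x',x)=\mathbb E\big(u(x')\overline{v(x)}\,\big|\,B(G\times G)\big)$$
is nonzero. By (C), it lies in $Z_{G\times0,\,0\times G}$, which is the product $\sigma$-algebra. So it defines a Hilbert–Schmidt operator $\mathsf K$ with $\langle\mathsf Kv,u\rangle=\|\kappa\|_2^2>0$.

It follows that $u$ correlates with an eigenspace of $\mathsf K\mathsf K^*$ for a nonzero eigenvalue. Let $F:G\to\mathbb C^d$ list an orthonormal basis of this eigenspace. Then $F$ is bounded and $\int FF^*=I$.

By slicing, Hilbert–Schmidt kernels in $B(G\times G)$ are closed under composition. They are also closed under adjoints. The spectral projection therefore has such a kernel, that is, $F(x')^*F(x)\in B(G\times G)$. Inserting $I=\int F(x+\gamma')F(x+\gamma')^*d\gamma'$ and slicing shows that $F(x+\gamma)^*F(x)\in B$ for every $\gamma$.

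Since $\int FF^*=I$, we can choose $\gamma_1,\gamma_2,\dots$ such that the vectors $F(x+\gamma_n)$ span $\mathbb C^d$ for almost every $x$. Gram–Schmidt, whose coefficients lie in $B$, turns them into a unitary matrix $U(x)$ with
$$U(x)^*U(x')\in B(G\times G),\qquad \rho_\gamma(x):=U(x)^*U(x+\gamma)\in B,\qquad U^*F\in B.$$

Let $\mu_x$ be the conditional law of $U$ given $B$. Then $\mu_{x+\gamma}=\mu_x\rho_\gamma(x)$, so the orbit of $\mu_x$ under right translations is constant. After multiplying $U$ on the right by a $B$-measurable unitary matrix, $\mu_x$ is a constant measure $\mu$. Now $\rho_\gamma$ takes values in the right stabilizer $C$ of $\mu$, so the coset $U(x)C$ is constant. After a constant left multiplication, $U$ is Haar distributed on the compact group $C$ and is independent of $B$.

The algebra $\mathcal Y=B\vee\sigma(U)$ is translation-invariant and contains $F$. By (C), the function $u'=\mathbb E(u|\mathcal Y)$ is a nonzero element of $Z$ with $\mathbb E(u'|B)=0$. Left multiplication of $U$ gives an action of $C$ on $L^\infty(\mathcal Y)$. This action commutes with translations and preserves conditional expectations onto $B$.

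**Reduction to a character.** On $L^\infty(\mathcal Y)$, the form $\langle u_\omega\rangle_{\mathbf H}$ is unchanged when one element of $C$ acts at both ends of an edge of the cube. Indeed, fix the increment $h_j$ along that edge. What remains is the form for the shortened list, and by induction it depends only on conditional expectations onto $B$.

Take commutators of these operations for two edges meeting at a vertex. This shows that $\overline{[C,C]}$ may act at any single vertex without changing the form. Since $\|u'\|_{\mathbf H}>0$, Fourier expansion on $C/\overline{[C,C]}$ gives bounded functions $b_\omega\in B$ and characters $\chi_\omega$ with
$$\chi_0\ne1,\qquad\langle b_\omega\chi_\omega(U)\rangle_{\mathbf H}\ne0.$$
Edge invariance forces $\chi_\omega=\chi_0^{(-1)^{|\omega|}}$.

Define $f$ by $e(f)=\chi_0(U)$. The first two claims of the lemma follow, and $\mathbb E(e(\Delta f)|\mathcal W)\neq0$. Every translation of the space of cubes preserves $\mathcal W$ and multiplies $e(\Delta f)$ by a unimodular function in $\mathcal W$. So $e(-\Delta f)\,\mathbb E(e(\Delta f)|\mathcal W)$ is a nonzero constant, and $\Delta f\in\mathcal W$. ∎

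### 4.2. Linearization

**Lemma 4.2.** *There is $F\in\mathcal U(B)$ such that $g=f-F$ satisfies $\delta g\in\sum_iC^1(H_i)$.*

*Proof.* For a space $\Omega\supset G$ and $n\in\{2,3\}$, let $\Omega_n=\Omega\times\prod_jH_{i(j)}^{n-1}$. Give it coordinates $x$ and $h_{j,l}$, $1\le l<n$, and set $h_{j,0}=0$. For a vertex $\omega\in\{0,\dots,n-1\}^m$, put $\pi_\omega=x+\sum_jh_{j,\omega_j}$.

For $\emptyset\ne S\subset[r]$, the *$S$-face* through $\omega$ consists of the vertices that agree with $\omega$ in every coordinate $j$ with $i(j)\notin S$. Attach to it the subspace $\pi_\omega^{-1}(H_S)$, where $H_S=\sum_{i\in S}H_i$. We have
$$\pi_\omega^{-1}(H_S)+\pi_{\omega'}^{-1}(H_{S'})=\pi_\omega^{-1}(H_{S''}),\qquad S''=S\cup S'\cup\{i(j):\omega_j\ne\omega_j'\}.$$
Thus the faces form a semilattice as in Lemma 2.1. Each face has at most $r-1$ upper covers, so that lemma applies by induction. Put
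$$\mathcal V_\omega=\mathcal U_{\{\text{faces containing }\omega\}},\qquad \mathcal L_\omega=\sum_i\mathcal U\big(P_{\pi_\omega^{-1}(H_i)}\big)\subset\mathcal V_\omega.$$

If $\omega_j\ne\omega'_j$, every face containing both $\omega$ and $\omega'$ contains the $\{i(j)\}$-face through $\omega$. So Lemma 2.1(b) gives
$$F_\omega\in\mathcal V_\omega\ \text{ for all }\omega,\quad \sum_\omega F_\omega\in\sum_\omega\mathcal L_\omega\quad\Longrightarrow\quad F_\omega\in\mathcal L_\omega\ \text{ for all }\omega.\tag{3}$$

Take $\Omega=G$ and $c=\Delta f$. On $\Omega_3$, let $c[\omega,\omega']$ be the value of $c$ on the cube with base vertex $\omega$ and opposite vertex $\omega'$. Cancellation gives
$$c[\mathbf 0,\mathbf 1]=\sum_{\omega\in\{0,1\}^m}(-1)^{|\omega|}c[\omega,\mathbf 2].\tag{4}$$
Since $c\in\mathcal W$, each term is measurable with respect to the faces meeting its cube. A face that meets both $\{0,1\}^m$ and $\prod_j\{\omega_j,2\}$ contains $\omega$. Apply Lemma 2.1(b), and then fix generic values of the $h_{j,2}$. We obtain $c=\sum_\omega F_\omega$ on $\Omega_2$, with $F_\omega\in\mathcal V_\omega$.

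Insert this decomposition into every term of (4). By (3), for $\omega\in\{0,1\}^m$,
$$F_\omega[\mathbf 0,\mathbf 1]-(-1)^{|\omega|}F_{\mathbf 0}(\pi_\omega,t)\in\mathcal L_\omega,\qquad t=(h_{j,2}-h_{j,\omega_j})_j.$$
The variable $t$ is a coordinate complementary to $\Omega_2$. Fix one generic value $t_0$ for all $\omega$, and put $F=F_{\mathbf 0}(\cdot,t_0)$. By slicing, $F\in\mathcal U(B)$ and $\Delta g\in\sum_\omega\mathcal L_\omega$.

Finally take $\Omega=G\times G$ and $w(x,\gamma)=g(x+\gamma)-g(x)$. By Lemma 4.1, $w\in B(G\times G)$, so $w\circ\pi_\omega\in\mathcal V_\omega$. Also $\Delta w\in\sum_\omega\mathcal L_\omega$, by pullback. Now (3) and slicing give $w\in\sum_i\mathcal U(P_{H_i\times0})$. In the coordinates $(x,x+\gamma)$, this is the claim. ∎

### 4.3. Conclusion

For $S\subset[r]$ and $\emptyset\ne J\subset[r]$, consider the complex
$$M(S;J)=C^\bullet(H_S)\Big/\sum_{l\in J}C^\bullet(H_S+H_l),$$
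where $H_\emptyset=0$. If $|J|=1$, it is exact in all degrees, including zero. This follows from Proposition 3, because both complexes have the constants as their $0$-cocycles.

For $i\notin J$, the sequence
$$0\to M(S\cup\{i\};J)\to M(S;J)\to M(S;J\cup\{i\})\to0$$
is exact. Injectivity is Lemma 2.1(b), applied in each $G^{j+1}$ to the semilattice of nonempty subsets of $[r]$. Here again each element has at most $r-1$ upper covers. By induction on $|J|$, every $M(S;J)$ is exact.

By Lemma 4.2, $g$ is a $0$-cocycle of $M(\emptyset;[r])$. Hence $g\in\sum_i\mathcal U(P_{H_i})$, and so $f=g+F\in B$. This contradicts Lemma 4.1 and proves Theorems 2 and 3. ∎

## 5. Proof of Theorem 1

### 5.1. Properties of the noise

Let $\mathcal F$ be the category of functors from finite-dimensional $\mathbb F_q$-spaces to $\mathbb F_p$-spaces. It is locally Noetherian [PS, SS], so direct sums of injective objects are injective.

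Let $I_b(W)$ be the space of functions $\mathrm{Hom}(W,\mathbb F_q^b)\to\mathbb F_p$, and let $\bar I_b(W)$ be the summand of functions vanishing at $0$. By Yoneda's lemma $I_b$ is injective. Also $I_b\otimes I_{b'}=I_{b+b'}$. Write $C(\cdot)$ for continuous $\mathbb F_p$-valued functions.

**(N1)** *For $\eta_0\in\mathsf N(U)$, let $\Omega(W')$ be the fibre of $\mathsf N(U\oplus W')$ over $\eta_0$. Then the functor $W'\mapsto C(\Omega(W'))$ is injective.*

The Magnus isomorphism [Se, I.1.5] identifies $\mathbb F_p[[F_b(W)]]$ with the noncommutative power series ring in the elements $[\ell]-1$. Thus $C(F_b(W))=\bigoplus_n\bar I_b(W)^{\otimes n}$, naturally in $W$. Moreover $I_b(U\oplus-)$ is a finite sum of copies of $I_b$. Hence $C(\mathsf N(U\oplus-))$ is injective. The fibre is a natural retract of $\mathsf N(U\oplus-)$, by the map $\eta\mapsto\eta\,s(\eta|_U)^{-1}s(\eta_0)$, where $s$ is pullback along the projection to $U$. This proves (N1).

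**(N2)** *The continuous homomorphisms $\mathsf N(W)\to\mathbb F_p$ form a functor containing infinitely many copies of every $\bar I_b$ as summands.* This is the universal property of free pro-$p$ groups.

**(N3)** *The restrictions of a noise to $U\oplus W_1$ and $U\oplus W_2$, inside $U\oplus W_1\oplus W_2$, are conditionally independent given its restriction to $U$.*

Indeed, $\mathsf N(U\oplus W_1\oplus W_2)$ maps onto the fibre product. A pair $\eta_1,\eta_2$ with common restriction $\eta_0$ lifts to $\eta_1\eta_0^{-1}\eta_2$, each factor being pulled back along a coordinate projection.

The arrays in Theorem 1 are clearly invariant. By (N3) with $U=0$, their restrictions to subspaces with zero intersection are independent. Hence they are ergodic. It remains to prove the converse.

### 5.2. Conditionally independent polynomial data

Let $X$ be invariant and ergodic. We may take its values in $[0,1]$. By the reverse martingale theorem, the $GL(n,\mathbb F_q)$-averages of a typical sample converge to the law of $X$. That sample therefore defines a Loeb measurable function $\tilde X$ on $\mathbb V^k$, where $\mathbb V$ is an ultraproduct of the spaces $\mathbb F_q^n$. For finite-dimensional $W\subset V$ and uniform $x\in\mathrm{Hom}(W,\mathbb V)$, the array $(\tilde X(xv))_v$ has the law of $X$ restricted to $W$.

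A *field of degree $d$* is an internal map $\varphi:\mathbb V^s\times\mathbb V^n\to\mathbb F_p$ that is polynomial of degree $\le d$ over $\mathbb F_p$ in its second argument. For a countable set $\Phi$ of fields and $U\le W$, put
$$Y_U(W)=\big(\varphi(xu;xw):\ \varphi\in\Phi,\ u\in U^s,\ w\in W^n\big),\qquad Y_{<U}(W)=(Y_{U'}(W))_{U'<U}.$$
We can choose $\Phi$ and a countable subspace $V'\subset\mathbb V$ so that the following hold for all $U\le W$.

1. $\tilde X(xv)$ is a function of $Y_U(U)$, where $U$ is the image of $v$.
2. $Y_U(W)$ is conditionally independent of $(Y_{U'}(W))_{U'\not\supset U}$ given $Y_{<U}(W)$.
3. The conditional laws of $Y_U(W)$ and $Y_{<U}(W)$ given $x|_U$ depend only on $Y_U(U)$ and $Y_{<U}(U)$, respectively.
4. $\Phi$ is closed under differences along $V'$ in the second argument, with the degree lowered by one.
5. For almost every $x|_U$, each function of finitely many coordinates of $Y_U(W)$ has averages over suitable finite subgroups of $\mathrm{Hom}(W/U,V')$ that converge uniformly to its conditional mean.

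To see this, first allow all fields. Then $Y_U(W)$ generates $P_{K_U}$, where $K_U=\mathrm{Hom}(W/U,\mathbb V)$. Since $K_U+K_{U'}=K_{U\cap U'}$, property 2 follows from Theorem 3 and Lemma 2.1(a). Property 1 is immediate, and property 3 follows by slicing. For countably many functions, Lemma 3.3 and the Borel–Cantelli lemma supply the subgroups in property 5. Each requirement calls for only countably many new fields or vectors. Enlarging $\Phi$ and $V'$ countably many times therefore gives properties 1–5.

### 5.3. Generating the data from noise

We construct $Y_U$ by induction on $\dim U\le k$. We use an equivariant Borel rule with the following properties.

- $Y_U(W)$ depends only on the variables $(\xi_u,\eta_u|_W)$ for frames $u$ in $U$.
- For almost all values of the $(\xi_u,\eta_u|_U)$, it is continuous in the $\eta_u|_W$. It is also natural under all linear maps $W\to W_1$ that are the identity on $U$.
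- Given the variables attached to frames of smaller dimension, its law is the conditional law given $Y_{<U}(W)$ from §5.2.

By property 2, such rules produce the correct joint law. By property 1 and equivariance, they then give Theorem 1.

**Initial choices.** Split each $\xi_u$ and each $\eta_u$ into countably many independent copies. Use the first copies of the $\xi_u$ to select the basis $u$ of $U$ with the smallest value. From now on use only fresh copies attached to this basis.

Sample $Y_U(U)$ from its conditional law given $Y_{<U}(U)$. For $U=0$ it is deterministic. Next, the homomorphisms $F_{\dim U}(W)\to\mathrm{Hom}(W,U)$ defined by the basis turn a noise into independent uniform linear maps $V\to U$. Let $\pi$ be the first of these that is the identity on $U$. Every $W\supset U$ now splits naturally as $U\oplus W'$, with $W'=W\cap\ker\pi$.

Condition on these choices, on the lower $\xi$'s, and on the lower noises restricted to $U$. Then $Y_{<U}(U\oplus W')$ is a continuous natural function on a fibre $\Omega_0(W')$ as in (N1), carrying Haar measure.

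This function has the same conditional law as in §5.2. Indeed, take a bounded function $g$ of it. By (N3) and by Fubini's theorem respectively, the squared $L^2$ norm of the conditional expectation of $g$ equals $\mathbb E[g(W'_1)\overline{g(W'_2)}]$ in both models. Here $W'_1,W'_2$ are independent copies of $W'$ over $U$. By property 3, this is also the squared norm of $\mathbb E(g|Y_{<U}(U))$. So the two conditional expectations coincide.

**Layers of increasing degree.** In the model of §5.2, fix $x|_U$. Regard the coordinates of $Y_U(U\oplus W')$ as functions on $\mathrm{Hom}(W',\mathbb V)$. Let $N^d(W')$ be the span of those of degree $\le d$. Let $R^d(W')$ be the unital algebra generated by $N^d(W')$ and all coordinates of $Y_{<U}$.

These are functors of $W'$. By property 3, they and their probability laws are determined by $Y_U(U)$, since a polynomial that vanishes almost everywhere vanishes identically. We already have a natural law-preserving algebra homomorphism $\alpha_0:R^0\to C(\Omega_0)$.

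*Claim. If $P\in N^d$ and $P\notin R^{d-1}$, then $\mathbb E(e(P/p)\,|\,R^{d-1})=0$.*

By property 4, translations in $\mathrm{Hom}(W',V')$ preserve $R^{d-1}$ and change $P$ by elements of $R^{d-1}$. So $e(-P/p)\,\mathbb E(e(P/p)|R^{d-1})$ is invariant under them, and is constant by property 5.

Suppose this constant is nonzero. Then $P$ is measurable with respect to $R^{d-1}$, so it agrees with some $P'\in R^{d-1}$ outside a set of measure $<2^{-d-4}$. By property 5, that set has density $<2^{-d-3}$ on every orbit of some finite subgroup $E\le\mathrm{Hom}(W',V')$. Since $P$ has degree $\le d$, the value $P(x)$ is, for every $x$, the majority value of
$$-\sum_{0\ne\omega\in\{0,1\}^{d+1}}(-1)^{|\omega|}P'(x+\omega\cdot h),\qquad h\in E^{d+1}.$$
Hence $P\in R^{d-1}$. This proves the claim.

The claim says that, given $R^{d-1}$, evaluation on $N^d$ is uniformly distributed among the linear functionals with the prescribed values on $N^d\cap R^{d-1}$.

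Suppose $\alpha_{d-1}:R^{d-1}\to C(\Omega_{d-1})$ has been constructed, where $\Omega_{d-1}=\Omega_0\times\mathsf N^{d-1}$. The target is injective by §5.1. So the restriction of $\alpha_{d-1}$ to $N^d\cap R^{d-1}$ extends to a natural linear map $\alpha:N^d\to C(\Omega_{d-1})$.

Let $Q=N^d/(N^d\cap R^{d-1})$, so that $Q(0)=0$. The natural map
$$Q(W')\to\bar I_d(W')\otimes Q(\mathbb F_q^d),\qquad y\mapsto(\ell\mapsto Q(\ell)y),$$
is injective. This is because a polynomial of degree $\le d$ on $\mathbb V^n$ is a fixed integer combination of its compositions with the projections onto at most $d$ of the $n$ coordinates. By (N2) we obtain a natural embedding $\beta:Q\to\mathrm{Hom}(\mathsf N,\mathbb F_p)$.

Take a fresh noise, restricted to $W'$, and assign to $P\in N^d$ the value $\alpha(P)+\beta(P)$. Given everything constructed so far, this functional has exactly the uniform law described above. All algebraic relations in $R^d$ therefore hold almost surely. By continuity and the full support of Haar measure, they hold everywhere. This defines $\alpha_d:R^d\to C(\Omega_d)$.

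The maps $\alpha$ and $\beta$ can be chosen to be Borel in the conditioning data. Build $\alpha$ along an exhaustion by finitely generated subfunctors, taking at each stage the first of the countably many candidates that works. Build $\beta$ from a greedily chosen basis of $Q(\mathbb F_q^d)$.

Letting $d\to\infty$ defines $Y_U$ with the three required properties. This completes the induction and the proof of Theorem 1. ∎
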